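\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\KK}{\mathbf K}
\newcommand{\Aff}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\fix}{\mathrm{fix}}

\title{Generic Triviality of Finite Groups of Birational Automorphisms in Degree at Least Seven}
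\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(L\) be a very ample line bundle on a smooth complex projective variety of
dimension at least \(2\). We show that, for \(d\ge 7\), a very general member of
\(|dL|\) has no nontrivial birational automorphism of finite order. This applies to
hypersurfaces and complete intersections of every dimension and every Fano index.
We also show that every proper subfield of the function field has index at least
\((\frac12-o(1))d\). The argument combines a degeneration to a fibration over a
non-uniruled base with a \(p\)-adic reduction of its generic fibre.
\end{abstract}

\setcounter{tocdepth}{2}
\setcounter{secnumdepth}{2}
\tableofcontents

\section{Introduction}

Our subject is the finite symmetries of the function field of a very general complete
intersection. For projective symmetries the picture is complete. A general
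hypersurface of degree at least \(3\) and dimension at least \(2\) has none, by
Matsumura and Monsky \cite[Theorem~5]{MM}. After work of Chen--Pan--Zhang \cite{CPZ}
and Lyu--Zhang \cite{LZ}, Cui obtained the same conclusion in higher codimension for
all multidegrees other than \((2,2)\) \cite[Theorem~1.1]{Cui}.

Much less is known about the group \(\Bir(X)\) of birational automorphisms when \(X\)
is Fano. Let \(X\subset\PP^{n+1}_\CC\) be a very general hypersurface of degree \(d\).
The Noether--Fano method gives \(\Bir(X)=\{1\}\) for \(d=n+1\ge4\) (see \cite{Kol19})
and for \(d=n\ge14\) \cite{Puk}. By reduction to positive characteristic, Chen, Ji and
Stapleton showed that \(\Bir(X)\) is torsion-free if \(d\ge 5\lceil (n+3)/6\rceil\), or
if \(n\) is even and \(d\ge3\lceil (n+3)/4\rceil\) \cite{CJS}. In these results the
degree grows linearly with the dimension. For stable irrationality, bounds independent
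of the dimension were found recently by Hotchkiss \cite{Hot} and by B\"ohning, von
Bothmer, Pirutka and Zhang \cite{BBPZ}. Stable irrationality does not rule out torsion
in \(\Bir(X)\), as conic bundles show.

We give a bound for torsion-freeness which depends neither on the dimension nor on the
ambient variety. We work over \(\CC\). Varieties are irreducible, and subfields of
function fields are assumed to contain the constants.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let \(V\) be a smooth projective variety of dimension at least \(2\), let \(L\) be a
very ample line bundle on \(V\), and let \(d\ge7\). Then a very general divisor
\(X\in|dL|\) has no nontrivial birational automorphism of finite order.
\end{theorem}

Some lower bound on \(d\) is necessary, since projection from a point makes a smooth
cubic hypersurface a double cover. Theorem~\ref{thm:p} below excludes elements of odd
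order for \(d=5,6\) when \(\dim X\ge8\). We do not settle the case \(d=4\), the
existence of involutions for \(d=5,6\), or the existence of elements of infinite order.

For a closed subvariety \(X'\subset\PP^M\), let \(\Aut_L(X')\) be its linear
automorphism group, that is, the group of automorphisms of \(X'\) which extend to
\(\PP^M\).

\begin{corollary}\label{cor:ci}
Let \(X\subset\PP^N\) be a very general hypersurface or complete intersection of
positive dimension, with at least one equation of degree \(\ge7\). Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \(\Bir(X)\) is torsion-free;
\item \(\CC(X)\) is not a finite Galois extension of any proper subfield;
\item \(\Aut_L(X')=\{1\}\) for every closed subvariety \(X'\subset\PP^M\) birational
to \(X\).
\end{enumerate}
\end{corollary}

Thus, in these degrees, the conclusion of the theorems of Matsumura--Monsky and Cui
holds on all projective models of \(X\) at once.

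\subsection{Method of proof}

As in \cite{CJS}, we specialize birational automorphisms in the sense of
Matsusaka--Mumford \cite{MaMu} and compare two primes. The difference lies in the
special fibre.

Fix a prime \(p\). We choose a complete intersection \(Y\subset V\), in most cases of
quadrics, whose codimension is large enough for \(Y\) not to be uniruled. For \(d>2p\)
we can degenerate \(X\) to a divisor with multiplicity \(p\) along \(Y\), however many
quadrics are used. This is why the dimension disappears from the bound. After a
blow-up, the special fibre acquires a component \(T\) which is fibred over \(Y\) in
hypersurfaces of degree \(p\). When \(Y\) is a divisor, the construction is a variant of
Mori's degeneration to a cyclic cover \cite{Mori}, used in \cite{Kol95,CJS}.

A monodromy argument shows that \(\Bir(T)\) acts trivially on \(Y\). It therefore acts
on the generic fibre \(F\) of \(T\to Y\). We construct a \(p\)-adic absolute value on
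\(\CC(Y)\) for which \(F\) reduces to a quasilinear hypersurface having exactly one
point over its own function field. Every rational self-map of \(F\) is then congruent to
the identity. This has two applications.

\subsubsection{Automorphisms of order prime to \texorpdfstring{$p$}{p}}

The first application restricts all finitely generated subgroups of \(\Bir(X)\). The
cases \(p=2\) and \(p=3\) together give Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:p}
Let \(V\) and \(L\) be as in Theorem~\ref{thm:main}, let \(p\) be a prime, and let
\(d\ge2p+1\). If \(p=2\), assume that \(d\ge7\) or \(\dim V\ge9\). Let \(X\in|dL|\) be
very general. Then every nontrivial finitely generated subgroup of \(\Bir(X)\) has
\(\ZZ/p\ZZ\) as a quotient. In particular, every finite subgroup of \(\Bir(X)\) is a
\(p\)-group.
\end{theorem}

\subsubsection{Rational maps of small degree}

The second application concerns finite extensions which need not be Galois.

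\begin{theorem}\label{thm:deg}
Let \(V\) and \(L\) be as in Theorem~\ref{thm:main}, let \(p\) be a prime, and let
\(d\ge2p+3\sqrt p\). Let \(X\in|dL|\) be very general. Then a dominant generically
finite rational map from \(X\) to any variety is birational or has degree at least
\(p\).
\end{theorem}

By the prime number theorem this gives the lower bound \((\frac12-o(1))d\), uniformly in
\(V\) and \(L\). It is optimal up to a factor \(2+o(1)\), since a hypersurface has a
projection of degree \(d-1\). Earlier bounds for Fano hypersurfaces, due to
Chen--Stapleton \cite{CS} and Fiammengo \cite{Fia}, concern ruled targets and conic
bundles, and require \(d\) to grow linearly with the dimension.

\section{Non-uniruled complete intersections}\label{sec:base}

From now on \(V\) and \(L\) are as in Theorem~\ref{thm:main}, and \(m:=\dim V\). This
section treats the base \(Y\) of the fibration. It also covers \(X\) itself when \(d\)
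is large compared with \(m\).

\subsection{Generic equations}

Fix a countable algebraically closed field \(k_0\subset\CC\) over which \(V\) and \(L\)
are defined. A tuple of sections of powers of \(L\) is \emph{generic} if its coordinates,
in bases defined over \(k_0\), are algebraically independent over \(k_0\). The
non-generic tuples form a countable union of hypersurfaces, and any two generic tuples
of the same degrees are conjugate under \(\Aut(\CC/k_0)\). It therefore suffices to prove
our theorems for one divisor with a generic equation. We may also replace \(\CC\) by any
algebraically closed extension of \(k_0\) of the same cardinality.

We need the following standard fact.

\begin{lemma}\label{lem:adj}
The bundle \(K_V+mL\) is globally generated unless \((V,L)\simeq(\PP^m,\cO(1))\). The
bundle \(K_V+(m+1)L\) is always globally generated.
\end{lemma}

\begin{proof}
Outside the excluded case we have \(L^m\ge2\). Let \(b\colon V_x\to V\) be the blow-up
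of a point \(x\), with exceptional divisor \(E\). Then \(b^*L-E\) is globally generated,
with top self-intersection \(L^m-1>0\). By Kawamata--Viehweg vanishing,
\[
K_{V_x}+m(b^*L-E)=b^*(K_V+mL)-E
\]
has no \(H^1\). Hence \(x\) is not a base point of \(K_V+mL\). The second assertion
follows, being clear for \(\PP^m\).
\end{proof}

\subsection{Self-correspondences}

Let \(G_1,\dots,G_c\in H^0(V,eL)\) be a generic tuple, and let \(Y\) be its zero locus.
Assume
\[
r:=\dim Y=m-c\ge1,\qquad ce\ge m+1 .
\]
Put \(A:=K_V+ceL\), and let \(W\subset H^0(Y,K_Y)\) be the image of \(H^0(V,A)\). By
Lemma~\ref{lem:adj}, \(A\) is globally generated. So \(W\ne0\), and \(Y\) is not
uniruled. The same lemma shows that \(A\) is very ample unless
\((V,L)\simeq(\PP^m,\cO(1))\) and \(ce=m+1\).

Let \(V'\) be the zero locus of \(G_1,\dots,G_{c-1}\). Then \(Y\) is a smooth hyperplane
section of \(V'\) in the embedding given by \(H^0(V,eL)\), and
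\[
H^r(Y,\CC)=H_\fix\oplus H_\van .
\]
Here \(H_\fix\) is the image of \(H^r(V',\CC)\), and \(H_\van\) is the kernel of the
Gysin map. The elements of \(W\) are residues of forms on \(V'\setminus Y\), so
\(W\subset H_\van\). By the Lefschetz theorem, \(H^r(V,\CC)\) injects into \(H_\fix\).
Therefore
\begin{equation}\label{eq:hr0}
h^{r,0}(Y)>h^{r,0}(V).
\end{equation}

We recall two facts on the monodromy group of the smooth hyperplane sections of \(V'\).
It acts trivially on \(H_\fix\) and irreducibly on \(H_\van\) \cite[\S3.2]{Voi}. Its
image on \(H_\van\) is either finite, or Zariski dense in the orthogonal or symplectic
group of the intersection form \cite[\S4.4]{Del}. Monodromy is used to exclude
automorphisms in a similar way in \cite{LZ}.

\begin{lemma}\label{lem:scalar}
Assume that \(A\) is very ample. Then every algebraic cycle of dimension \(r\) on
\(Y\times Y\) acts on \(W\) by a scalar.
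\end{lemma}

\begin{proof}
We have \(\dim W\ge2\) and \(W\oplus\overline W\subset H_\van\), so
\(\dim H_\van\ge4\). Suppose that the monodromy is finite. By the theorem of the fixed
part, applied on a finite cover, the Hodge decomposition of \(H_\van\) is flat, hence
monodromy invariant. It has at least two nonzero summands, which contradicts
irreducibility. So the monodromy is Zariski dense, and each of its subgroups of finite
index acts irreducibly on \(H_\van\).

The section \(G_c\) is generic over a field of definition of \(V'\). Hence the given
cycle spreads out over a smooth variety dominating the space of smooth hyperplane
sections. Its action on \(H^r(Y,\CC)\) therefore commutes with a subgroup of finite
index in the monodromy group. By Schur's lemma it preserves \(H_\van\) and acts on it by
a scalar.
\end{proof}

\begin{proposition}\label{prop:base}
If \(A\) is very ample or \(r\ge3\), then \(\Bir(Y)=\{1\}\).
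\end{proposition}

\begin{proof}
Suppose that \(A\) is very ample. By Lemma~\ref{lem:scalar}, a birational automorphism
acts on \(W\) by a scalar, which is nonzero. It thus fixes all ratios of elements of
\(W\), and these generate \(\CC(Y)\).

Otherwise \(Y\subset\PP^m\) is a complete intersection of dimension \(r\ge3\) with
trivial canonical bundle. Its birational automorphisms are isomorphisms in codimension
one, and its Picard group is generated by \(\cO(1)\), so they are linear. The multidegree
is not \((2)\) or \((2,2)\), because \(ce=m+1\ge5\). We conclude by
\cite[Theorem~5]{MM} if \(c=1\), and by \cite[Theorem~1.1]{Cui} if \(c\ge2\).
\end{proof}

\section{Hypersurfaces of degree \texorpdfstring{$p$}{p} over the base}\label{sec:fibre}

Throughout this section \(p\) is a prime. Put \(s:=3\) if \(p\) is odd, and \(s:=4\) if
\(p=2\). Let \(e,c\ge2\) and \(r:=m-c\). We call \((e,c)\) \emph{admissible} for
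\((p,d)\) if
\[
ce\ge m+1,\qquad r\ge s,
\]
and one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(d\ge pe+1\) and \(c\le r+2\);
\item \(p\) is odd, \(d\ge pe+2\), and \(c\le1+r(r+1)/2\).
\end{enumerate}
Case (ii) is needed only for Theorem~\ref{thm:deg}. We fix an admissible pair, take
\(Y\) as in Section~\ref{sec:base}, and put \(K:=\CC(Y)\).

\subsection{A quasilinear hypersurface}

Let \(\kappa:=\overline\FF_p(x_1,\dots,x_r)\). We choose monomials
\(x^{\alpha_0},\dots,x^{\alpha_c}\) as follows. Put \(x^{\alpha_0}:=x_1\cdots x_s\). In
case (i), let \(x^{\alpha_1},\dots,x^{\alpha_c}\) be the first \(c\) terms of the list
\[
1,\ x_1,\ \dots,\ x_r,\ x_1x_2 .
\]
In case (ii), let them be distinct squarefree monomials of degree at most \(2\), with
\(x^{\alpha_1}=1\).

\begin{lemma}\label{lem:exp}
The \(pc\) vectors \(i\alpha_0+\alpha_j\), for \(0\le i<p\) and \(1\le j\le c\), are
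distinct modulo \(p\).
\end{lemma}

\begin{proof}
A nonzero multiple of \(\alpha_0\) in \(\FF_p^r\) has \(s\) equal nonzero entries. For
\(1\le j<j'\le c\), the vector \(\alpha_j-\alpha_{j'}\) is nonzero and has entries in
\(\{0,1,-1\}\). At most two entries equal \(1\), and at most two equal \(-1\). This
settles the case of odd \(p\). If \(p=2\) we are in case (i), where
\(\alpha_j-\alpha_{j'}\) has at most three nonzero entries.
\end{proof}

Let \(F_0\subset\PP^c_\kappa\) be the hypersurface
\begin{equation}\label{eq:F0}
\sum_{j=0}^c x^{\alpha_j}u_j^p=0 .
\end{equation}
Hypersurfaces of this shape are called quasilinear. Their points over any field form a
linear space, a fact which underlies the work of Totaro \cite{Tot} and Scully \cite{Scu}
on their birational geometry. We check directly that, over the function field of
\(F_0\), this linear space is a point.

\begin{lemma}\label{lem:onepoint}
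The scheme \(F_0\) is integral. If \(\lambda\) is a finite separable extension of
\(\kappa(F_0)\), then \(F_0(\lambda)\) consists of the tautological point only.
\end{lemma}

\begin{proof}
Set \(u_0=1\). The equation becomes \(u_1^p+h=0\), where
\[
h=x^{\alpha_0}+\sum_{j=2}^c x^{\alpha_j}U_j,\qquad U_j:=u_j^p .
\]
Put \(M:=\kappa(u_2,\dots,u_c)\). The ring \(\kappa[U_2,\dots,U_c]\) is free over
\(\kappa^p[U_2,\dots,U_c]\), with basis the monomials in \(x\) whose exponents are less
than \(p\). Consider its \(pc\) elements
\[
h^ix^{\alpha_j},\qquad 0\le i<p,\quad 1\le j\le c .
\]
At \(U=0\) they become the monomials \(x^{i\alpha_0+\alpha_j}\), which are linearly
independent over \(\kappa^p\) by Lemma~\ref{lem:exp}. So their coordinate matrix has a
nonzero minor of size \(pc\), and they are linearly independent over
\(M^p=\kappa^p(U_2,\dots,U_c)\).

In particular \(h\notin M^p\), so \(F_0\) is integral. Moreover
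\(\kappa(F_0)^p=M^p(h)\) is spanned over \(M^p\) by \(1,h,\dots,h^{p-1}\). Hence
\(x^{\alpha_1},\dots,x^{\alpha_c}\) are linearly independent over \(\kappa(F_0)^p\). They
remain so over \(\lambda^p\), because \(\lambda/\kappa(F_0)\) is separable.

Now let \((w_0:\dots:w_c)\in F_0(\lambda)\). Subtracting \(w_0^p\) times the equation
satisfied by the tautological point \((1:u_1:\dots:u_c)\), we get
\[
\sum_{j=1}^c x^{\alpha_j}(w_j-w_0u_j)^p=0 .
\]
Thus \(w_j=w_0u_j\) for all \(j\).
\end{proof}

\subsection{A \texorpdfstring{$p$}{p}-adic absolute value on the base}

We consider tuples \(a=(a_I)\), where \(I\) runs through the multi-indices in
\(\ZZ_{\ge0}^c\) with \(|I|\le p\), and
\[
a_I\in H^0\bigl(V,(d-e|I|)L\bigr).
\]
Given also \(\ell_0\in H^0(V,L)\) not vanishing identically on \(Y\), we form
\begin{equation}\label{eq:q}
q:=\sum_{|I|\le p}\frac{a_I}{\ell_0^{\,d-e|I|}}\Big|_Y\;
u_0^{p-|I|}u_1^{I_1}\cdots u_c^{I_c}\ \in K[u_0,\dots,u_c].
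\end{equation}

\begin{lemma}\label{lem:red}
There are a section \(\ell_0\), a tuple \(a\) with \((G_1,\dots,G_c,a)\) generic, and a
non-archimedean absolute value on \(K\) with residue field \(\kappa\), such that \(q\)
has integral coefficients and reduces to the form in \eqref{eq:F0}.
\end{lemma}

\begin{proof}
Embed \(Y\) by \(H^0(V,L)\). Since \(Y\) is not covered by lines, its dual variety is a
hypersurface. A general tangent hyperplane \(\ell_*\in H^0(V,L)\) therefore cuts out on
\(Y\) a divisor with an ordinary double point \(y\). Choose
\(\ell_0,\dots,\ell_r\in H^0(V,L)\) such that \(\ell_0(y)\ne0\) and the functions
\(y_i:=\ell_i/\ell_0\), \(1\le i\le r\), are local parameters on \(Y\) at \(y\). All
nondegenerate complex quadratic forms in \(r\) variables are equivalent. After a linear
change of \(\ell_1,\dots,\ell_r\), we may thus assume
\begin{equation}\label{eq:hess}
\ell_*/\ell_0=y_1y_2+p\,(y_3^2+\dots+y_r^2)+(\text{terms of order}\ge3).
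\end{equation}

Fix an isomorphism of fields \(\CC\simeq\CC_p\), and an affine neighbourhood
\(\Spec R\subset Y\) of \(y\) on which \(\ell_0\) does not vanish. By the \(p\)-adic
inverse function theorem, the Taylor series at \(y\) of a finite set of generators of
\(R\) converge on the polydisc \(|y_i|\le|\varpi|\), for every sufficiently small
\(\varpi\in\CC_p^\times\). Substituting \(y_i=\varpi x_i\) embeds \(R\) in the Tate
algebra \(\CC_p\langle x_1,\dots,x_r\rangle\). The Gauss norm then defines an absolute
value on \(K\). Its residue field is contained in \(\kappa\) and contains
\(\overline\FF_p\) and the \(x_i\), so it equals \(\kappa\). For small \(\varpi\),
formula \eqref{eq:hess} shows that the sections
\begin{equation}\label{eq:list}
\ell_0,\quad \ell_1/\varpi,\quad\dots,\quad \ell_r/\varpi,\quad \ell_*/\varpi^2,
\end{equation}
divided by \(\ell_0\), have residues \(1,x_1,\dots,x_r,x_1x_2\).

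For \(1\le j\le c\) there is a product \(b_j\) of \(d-pe\) sections from
\eqref{eq:list} such that \(b_j/\ell_0^{\,d-pe}\) has residue \(x^{\alpha_j}\). Indeed,
at most one factor other than \(\ell_0\) is needed in case (i), and at most two in case
(ii). Since \(d\ge s\), there is likewise a product \(b_0\) of \(d\) such sections for
which \(b_0/\ell_0^{\,d}\) has residue \(x^{\alpha_0}\).

Let \(a^\circ\) be the tuple whose entry at the monomial \(u_j^p\) is \(b_j\), for
\(0\le j\le c\), and whose other entries vanish. It has the required reduction, and so
does every tuple in a small \(p\)-adic polydisc around \(a^\circ\). Discs in \(\CC_p\)
are uncountable. Choosing coordinates one at a time, we find in this polydisc a tuple
\(a\) such that \((G_1,\dots,G_c,a)\) is generic.
\end{proof}

\subsection{Rigidity of the generic fibre}

Fix the data of Lemma~\ref{lem:red}, and let \(F\subset\PP^c_K\) be the hypersurface
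\(q=0\). Let \(\cO_K\) be the valuation ring, and set \(u_0=1\). The coefficient of
\(u_1^p\) in \(q\) is a unit. Hence \(\cO_K[u_1,\dots,u_c]/(q)\) is free over \(\cO_K\),
with basis the monomials of degree less than \(p\) in \(u_1\). Its reduction is a domain
by Lemma~\ref{lem:onepoint}. So the maximum norm in this basis is multiplicative, \(F\) is
integral, and we obtain an absolute value on \(K(F)\) with residue field \(\kappa(F_0)\).

Call a finite field extension \emph{small} if it is a tower of extensions of degree less
than \(p\). The trivial extension is small.

\begin{proposition}\label{prop:rigid}
Let \(E/K(F)\) be a small extension, with any extension of the absolute value. Then every
\(K\)-morphism \(\Spec E\to F\) is dominant, and the resulting \(K\)-embedding
\(\iota\colon K(F)\to E\) satisfies
\begin{equation}\label{eq:close}
|\iota(g)-g|<|g|\qquad\text{for all }g\in K(F)^\times .
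\end{equation}
\end{proposition}

\begin{proof}
The residue field \(\lambda\) of \(E\) is a small extension of \(\kappa(F_0)\), hence a
separable one. Write the given point as \((w_0:\dots:w_c)\) with \(\max|w_j|=1\). Its
reduction lies in \(F_0(\lambda)\), so it is the tautological point by
Lemma~\ref{lem:onepoint}. We may therefore assume that \(w_0=1\), and then
\(|w_j-u_j|<1\) for all \(j\).

Up to a factor in \(K^\times\), a nonzero element of \(K[u_1,\dots,u_c]/(q)\) has the
form \(P(u)\), where \(P\) has coefficients in \(\cO_K\) and \(|P(u)|=1\). For such an
element, \(|P(w)-P(u)|<1\). In particular \(P(w)\ne0\), so the morphism is dominant.
We also obtain \eqref{eq:close} for these elements. The elements \(g\) with
\(|\iota(g)/g-1|<1\) form a multiplicative group, so \eqref{eq:close} holds in general.
\end{proof}

\begin{corollary}\label{cor:nonruled}
No small extension of \(K(F)\) is the function field of a ruled complex variety.
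\end{corollary}

\begin{proof}
Suppose that a small extension has the form \(E=B(z)\), with \(z\) transcendental over a
subfield \(B\supset\CC\). Since \(Y\) is not uniruled, \(K\subset B\). The tautological
\(B(z)\)-point of the projective variety \(F\) specializes at \(z=0\) to a \(B\)-point.
Regard the latter as an \(E\)-point. It is not dominant, because \(B\) has transcendence
degree \(\dim F-1\) over \(K\). This contradicts Proposition~\ref{prop:rigid}.
\end{proof}

\section{Automorphisms of order prime to \texorpdfstring{$p$}{p}}\label{sec:aut}

We keep the admissible pair \((e,c)\) and the data of Section~\ref{sec:fibre}. We first
realize \(K(F)\) as a residue field of the function field of a generic divisor. We then
show that all birational automorphisms specialize to it, and deduce
Theorem~\ref{thm:p}.

\subsection{The degeneration}

Let \(t\) be the coordinate on \(\Aff^1\), and put
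\begin{equation}\label{eq:Phi}
\Phi:=\sum_{|I|\le p}a_I\,G_1^{I_1}\cdots G_c^{I_c}\,t^{\,p-|I|}\ \in H^0(V,dL)[t].
\end{equation}
Let \(\KK:=\bigcup_\nu\CC((t^{1/\nu}))\) be the field of Puiseux series, and let
\(X\subset V_\KK\) be the divisor \(\Phi=0\). The coordinates of \(a_0\in H^0(V,dL)\) are
algebraically independent over the field generated over \(k_0\) by \(t\) and all the other
data. Hence \(\Phi\) is a generic section over \(\KK\), and it suffices to study \(X\).

Let \(\mathcal V\) be the blow-up of \(V\times\Aff^1\) along \(Y\times\{0\}\), and let
\(\mathcal I\) be the ideal of the centre. The fibre of \(\mathcal V\) over \(0\) is a
reduced normal crossing divisor \(\widetilde V+\mathcal E\). Here \(\widetilde V\) is the
blow-up of \(V\) along \(Y\), and the exceptional divisor \(\mathcal E\) is a
\(\PP^c\)-bundle over \(Y\). We regard \(\Phi\) as a section of \(dL-p\mathcal E\) on
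\(\mathcal V\), and let \(\mathcal X\) be its zero locus. Set
\[
Z:=\mathcal X\cap\widetilde V,\qquad T:=\mathcal X\cap\mathcal E,
\]
and let \(\pi\colon T\to Y\) be the projection.

\begin{lemma}\label{lem:model}
The following statements hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \(\mathcal X\) is smooth, and its fibre over \(0\) is the reduced normal crossing
divisor \(Z+T\). Both \(Z\) and \(T\) are smooth and irreducible.
\item The generic fibre of \(\pi\) is \(F\), and it is geometrically integral.
\item \(H^0(T,\Omega_T^r)=\pi^*H^0(Y,K_Y)\), and there is no dominant rational map
\(Z\dashrightarrow T\).
\item Every automorphism of \(\CC(T)=K(F)\) over \(\CC\) is the identity on \(K\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As \(a\) varies, the sections \eqref{eq:Phi} generate
\(\mathcal I^p\otimes L^{\otimes d}\). They thus form a base-point-free system on
\(\mathcal V\). Since \(a\) is generic, Bertini's theorem shows that \(\mathcal X\) is
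smooth and transversal to \(\widetilde V\), to \(\mathcal E\), and to their intersection.
The sheaf \(\mathcal I\otimes L^{\otimes e}\) is globally generated. This gives a closed
embedding \(\mathcal V\subset V\times\Aff^1\times\PP^M\) under which \(\cO(1)\) restricts
to \(eL-\mathcal E\). Since \(d>pe\), the class
\[
dL-p\mathcal E=(d-pe)L+p(eL-\mathcal E)
\]
is ample on \(\widetilde V\) and on \(\mathcal E\). So \(Z\) and \(T\) are smooth ample
divisors in these varieties, and they are connected.

(2) On the chart where \(\ell_0\ne0\) and \(t\) generates \(\mathcal I\), put
\(u_j:=G_j/(t\ell_0^e)\). Then \(\Phi/(t^p\ell_0^d)\) restricts on \(\mathcal E\) to
\eqref{eq:q} with \(u_0=1\). So the generic fibre is \(F\). It is smooth by generic
smoothness, and it is a hypersurface in \(\PP^c_K\) with \(c\ge2\). Hence it is
geometrically integral.

(3) Since \(c\ge2\), we have \(r<m-1=\dim T=\dim Z\). The Lefschetz theorem gives
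\[
H^{r,0}(T)=H^{r,0}(\mathcal E)=H^{r,0}(Y),\qquad
H^{r,0}(Z)=H^{r,0}(\widetilde V)=H^{r,0}(V).
\]
By \eqref{eq:hr0}, \(h^{r,0}(Z)<h^{r,0}(T)\), so \(Z\) does not dominate \(T\).

(4) Let \(g\in\CC(T)\). By (3), we have \(dg\wedge\eta=0\) for all
\(\eta\in H^0(T,\Omega^r_T)\) exactly when \(dg=0\) in \(\Omega_{\CC(T)/K}\). This means
that \(g\) is algebraic over \(K\), hence that \(g\in K\) by (2). Birational automorphisms
preserve the space of regular \(r\)-forms, so they preserve \(K\). They act trivially on
it by Proposition~\ref{prop:base}, since \(r\ge3\).
\end{proof}

\subsection{Specialization}

Call a valuation of \(\KK(X)\) \emph{divisorial} if it extends the \(t\)-adic valuation
of \(\KK\) and its residue field has transcendence degree \(m-1\) over \(\CC\). Such a
valuation restricts to the Gauss valuation on a subfield \(\KK(z_1,\dots,z_{m-1})\) of
finite index. Its value group is therefore \(\QQ\), and its residue field is finitely
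generated over \(\CC\). The component \(T\) has multiplicity one, so it defines a
divisorial valuation \(v_T\) with residue field \(\CC(T)\).

\begin{proposition}\label{prop:unique}
Let \(v\) be a divisorial valuation of \(\KK(X)\) whose residue field is isomorphic over
\(\CC\) to a small extension of \(\CC(T)\). Then \(v=v_T\).
\end{proposition}

\begin{proof}
Let \(\mathcal X_\nu\) be the base change of \(\mathcal X\) to \(\CC[[\tau]]\), where
\(\tau^\nu=t\). For all sufficiently divisible \(\nu\), the restriction \(v_\nu\) of \(v\)
to the function field of \(\mathcal X_\nu\) has the same residue field as \(v\). Up to
scaling, \(v_\nu\) is then the order of vanishing along a prime divisor on a normal
modification of \(\mathcal X_\nu\).

The scheme \(\mathcal X_\nu\) is regular away from \(Z\cap T\), where it has local
equation \(\xi_1\xi_2=\tau^\nu\). The usual resolution \(\mathcal X'_\nu\) adds to the
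special fibre only components which are ruled over \(Z\cap T\). By Abhyankar's theorem,
every exceptional divisor of a normal modification of a regular excellent scheme is ruled
\cite[VI.1.2]{Kol96}.

The residue field of \(v_\nu\) is not ruled, by Corollary~\ref{cor:nonruled}. So the
centre of \(v_\nu\) on the proper model \(\mathcal X'_\nu\) is \(Z\) or \(T\). The first
possibility is excluded by Lemma~\ref{lem:model}(3). Thus \(v\) and \(v_T\) agree on the
function field of \(\mathcal X_\nu\) for all sufficiently divisible \(\nu\), and these
fields exhaust \(\KK(X)\).
\end{proof}

The last ingredient is a form of Minkowski's argument for congruence subgroups; compare
\cite[Proposition~2.1]{CJS}.

\begin{lemma}\label{lem:lead}
Let \(E\) be a field with a non-archimedean absolute value of residue characteristic \(0\)
or \(p\). Let \(\Gamma\) be a nontrivial finitely generated group of automorphisms of
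\(E\) such that \(|\gamma h-h|<|h|\) for all \(\gamma\in\Gamma\) and \(h\in E^\times\).
Then \(\Gamma\) has \(\ZZ/p\ZZ\) as a quotient.
\end{lemma}

\begin{proof}
The hypothesis implies that \(\Gamma\) acts by isometries. Choose \(g\in E\) not fixed by
\(\Gamma\), and let \(\delta>0\) be the maximum of \(|\gamma g-g|\) over a finite set of
generators. The identity
\[
\gamma\gamma'g-g=(\gamma g-g)+\gamma(\gamma'g-g)
\]
shows that \(|\gamma g-g|\le\delta\) for all \(\gamma\in\Gamma\). By hypothesis,
\(\Gamma\) acts trivially on
\[
D:=\{h\in E:|h|\le\delta\}\,/\,\{h\in E:|h|<\delta\}.
\]
The same identity then shows that \(\gamma\mapsto\gamma g-g\) is a nonzero homomorphism
\(\Gamma\to D\). Now \(D\) is a vector space over the residue field. So the image is a
nonzero finitely generated abelian group which is free or killed by \(p\). In both cases
it surjects onto \(\ZZ/p\ZZ\).
\end{proof}

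\begin{proof}[Proof of Theorem~\ref{thm:p}]
Suppose first that \(d\ge m+1\). We apply Proposition~\ref{prop:base} to the generic
divisor itself, with \(c=1\) and \(e=d\). Either \(K_V+dL\) is very ample, or \(d=m+1\)
and the divisor has dimension \(d-2\ge3\). So its birational automorphism group is
trivial.

Now let \(m\ge d\). We choose an admissible pair of type (i). If \(p\) is odd, or if
\(p=2\) and \(m\ge9\), take
\[
e=2,\qquad c=\Bigl\lceil\frac{m+1}2\Bigr\rceil,\qquad
r=\Bigl\lfloor\frac{m-1}2\Bigr\rfloor .
\]
Then \(c\le r+2\). We also have \(r\ge s\), since \(m\ge d\ge7\) for odd \(p\). In the
remaining case \(p=2\), \(d\ge7\) and \(m\in\{7,8\}\). Here we take \(e=c=3\), so that
\(ce=9\ge m+1\), \(r\ge4\) and \(pe=6<d\).

Let \(X\) be the generic divisor \eqref{eq:Phi}, and let \(\Gamma\) be a nontrivial
finitely generated subgroup of \(\Aut(\KK(X)/\KK)\). By Proposition~\ref{prop:unique},
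\(\Gamma\) fixes \(v_T\), so it acts on the residue field. By
Lemma~\ref{lem:model}(4), this action is a homomorphism
\[
\operatorname{sp}\colon\Gamma\longrightarrow\Aut\bigl(K(F)/K\bigr).
\]

Suppose that \(\operatorname{sp}\) is trivial. Every nonzero element of \(\KK(X)\) is the
product of an element of \(\KK^\times\) and a unit for \(v_T\). Hence \(\Gamma\) satisfies
the hypothesis of Lemma~\ref{lem:lead} for the absolute value defined by \(v_T\).

Suppose that \(\operatorname{sp}\) is nontrivial. By Proposition~\ref{prop:rigid} with
\(E=K(F)\), the group \(\operatorname{sp}(\Gamma)\) satisfies the hypothesis of
Lemma~\ref{lem:lead} for the \(p\)-adic absolute value on \(K(F)\).

In both cases \(\Gamma\) surjects onto \(\ZZ/p\ZZ\). In particular \(\Bir(X)\) has no
element of prime order different from \(p\), so its finite subgroups are \(p\)-groups.
\end{proof}

\section{Rational maps of small degree}\label{sec:deg}

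Here we establish Theorem~\ref{thm:deg}. The statement is empty for \(p=2\), so throughout
this section \(p\) is odd. The first lemma uses the trace of differential forms, as in the
study of measures of irrationality in \cite{BDELU}.

\begin{lemma}\label{lem:trace}
Let \(Y\) be as in Section~\ref{sec:base}, with \(ce\ge m+p-1\). Let \(\pi\colon S\to Y\)
be a surjective morphism from a smooth projective variety such that
\(H^0(S,\Omega_S^r)=\pi^*H^0(Y,K_Y)\). Then every subfield of \(\CC(S)\) of index less
than \(p\) contains \(\CC(Y)\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:adj}, \(A\) is the sum of a globally generated bundle and \((p-2)L\).
So \(A\) is very ample, and any \(p-1\) distinct points of \(Y\) impose independent
conditions on \(W\).

After blowing up \(S\), we may assume that the subfield is given by a morphism
\(f\colon S\to S'\) of degree \(\mu<p\), with \(S'\) smooth and projective. For
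\(\omega\in W\), write \(f^*f_*\pi^*\omega=\pi^*\omega'\). If \(H\) is an ample class on
\(S\), and \(\delta\) is its degree on a general fibre of \(\pi\), then
\[
\delta\,\omega'=\pi_*\bigl(H^{\dim S-r}\cup f^*f_*\pi^*\omega\bigr).
\]
The right side is the action on \(\omega\) of an algebraic cycle on \(Y\times Y\). By
Lemma~\ref{lem:scalar}, \(\omega'=\beta\omega\) for a constant \(\beta\) independent of
\(\omega\).

Let \(B\subset S\) be a small ball around a general point. Let
\(g_1=\mathrm{id},g_2,\dots,g_\mu\colon B\to S\) be the local biholomorphisms with
\(f\circ g_i=f\). Let \(\pi_1=\pi,\pi_2,\dots,\pi_l\) be the distinct maps among the
\(\pi\circ g_i\), with multiplicities \(n_1,\dots,n_l\). On \(B\) we have
\[
(n_1-\beta)\,\pi_1^*\omega+\sum_{j=2}^l n_j\,\pi_j^*\omega=0\qquad(\omega\in W).
\]
Suppose that \(l\ge2\). Choose \(b\in B\) such that the points \(\pi_j(b)\) are distinct
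and \(\pi_2\) is a submersion at \(b\). As \(l\le p-1\), some \(\omega\in W\) is nonzero
at \(\pi_2(b)\) and vanishes at the other points. This contradicts the displayed identity.
So \(l=1\), and \(\pi\) is constant on a general fibre of \(f\). Hence
\(\CC(Y)\subset\CC(S')\).
\end{proof}

\begin{lemma}\label{lem:Tsub}
In the situation of Section~\ref{sec:aut}, assume that \(ce\ge m+p-1\). Then \(\CC(T)\)
has no proper subfield of index less than \(p\).
\end{lemma}

\begin{proof}
Let \(M\subset\CC(T)=K(F)\) have index \(\mu\) with \(1<\mu<p\). By
Lemmas~\ref{lem:model}(3) and~\ref{lem:trace}, \(K\subset M\). A Galois closure \(E\) of
\(K(F)/M\) is a small extension of \(K(F)\). Let
\(\iota_1,\dots,\iota_\mu\colon K(F)\to E\) be the embeddings over \(M\), and choose
\(g\in K(F)^\times\) of trace zero over \(M\). Proposition~\ref{prop:rigid} gives
\[
|\mu g|=\Bigl|\sum_{i=1}^\mu\bigl(\iota_i(g)-g\bigr)\Bigr|<|g| .
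\]
This is impossible, because \(|\mu|=1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deg}]
If \(d\ge m+p-1\), apply Lemma~\ref{lem:trace} with \(S=Y\) equal to the generic divisor.
Assume now that \(m\ge d-p+2\). Take \(e=2\) and \(c=\lceil(m+p-1)/2\rceil\). Then
\[
r\ge\frac{m-p}2\ge\frac{d-2p+2}{2}\ge1+\frac32\sqrt p>3,\qquad
c-r\le p\le\frac{r(r-1)}2 .
\]
Also \(d\ge2p+2\). So \((e,c)\) is admissible of type (ii), and \(ce\ge m+p-1\).

Let \(X\) be the generic divisor \eqref{eq:Phi}, and let \(M\subset\KK(X)\) be a subfield
of index \(\mu<p\) containing \(\KK\). Let \(w\) be the restriction of \(v_T\) to \(M\).
Its residue field has index at most \(\mu\) in \(\CC(T)\), so it equals \(\CC(T)\) by
Lemma~\ref{lem:Tsub}.

Every extension of \(w\) to \(\KK(X)\) is therefore divisorial, with residue field of
degree at most \(\mu\) over \(\CC(T)\). By Proposition~\ref{prop:unique}, \(v_T\) is the
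only extension. Its residue degree is \(1\). Its ramification index is \(1\) as well, since
both value groups are \(\QQ\). In residue characteristic \(0\), the degree of a finite
extension is the sum, over all extensions of a valuation, of the products of ramification
index and residue degree. Hence \(\mu=1\).
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since \(d\ge7\), Theorem~\ref{thm:p} applies both to \(p=2\) and to \(p=3\). A finite
subgroup of \(\Bir(X)\) is thus a \(2\)-group and a \(3\)-group, so it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
We may assume that the coefficients of the equations of \(X\) are algebraically independent
over \(\QQ\). Omit one equation of degree \(d\ge7\), and let \(V\) be the smooth variety
defined by the others. The restriction map \(H^0(\PP^N,\cO(d))\to H^0(V,\cO(d))\) is
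surjective, so \(X\) is a generic divisor in \(|\cO_V(d)|\). Theorem~\ref{thm:main} gives
(1), and (2) follows by Galois theory.

For (3), note that \(\Aut_L(X')\) is a linear algebraic group which embeds in \(\Bir(X)\).
It is torsion-free by (1). The Zariski closure of the group generated by a nontrivial
semisimple element contains nontrivial torsion, so \(\Aut_L(X')\) is unipotent. If it were
nontrivial, it would contain the additive group. By Rosenlicht's theorem, \(X\) would then be
birational to a product \(B\times\PP^1\). Such a product has an involution, which
contradicts (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDELU}
F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery,
\emph{Measures of irrationality for hypersurfaces of large degree},
Compos. Math. 153 (2017), 2368--2393.

\bibitem{BBPZ}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang,
\emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

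\bibitem{CJS}
N.~Chen, L.~Ji and D.~Stapleton,
\emph{Fano hypersurfaces with no finite order birational automorphisms},
arXiv:2208.07396.

\bibitem{CS}
N.~Chen and D.~Stapleton,
\emph{Fano hypersurfaces with arbitrarily large degrees of irrationality},
Forum Math. Sigma 8 (2020), e24.

\bibitem{CPZ}
X.~Chen, X.~Pan and D.~Zhang,
\emph{Automorphism and cohomology II: complete intersections}, arXiv:1511.07906.

\bibitem{Cui}
Z.~Cui, \emph{Generic triviality of linear automorphisms of complete intersections},
arXiv:2609.17050.

\bibitem{Del}
P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{Fia}
E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem{Hot}
J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five},
arXiv:2610.10509.

\bibitem{Kol95}
J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995), 241--249.

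\bibitem{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kol19}
J.~Koll\'ar, \emph{The rigidity theorem of
Fano--Segre--Iskovskikh--Manin--Pukhlikov--Corti--Cheltsov--de Fernex--Ein--Musta\c t\u a--Zhuang},
arXiv:1807.00863.

\bibitem{LZ}
R.~Lyu and D.~Zhang,
\emph{Generic triviality of automorphism groups of complete intersections},
arXiv:2404.11037.

\bibitem{MM}
H.~Matsumura and P.~Monsky, \emph{On the automorphisms of hypersurfaces},
J. Math. Kyoto Univ. 3 (1963/64), 347--361.

\bibitem{MaMu}
T.~Matsusaka and D.~Mumford,
\emph{Two fundamental theorems on deformations of polarized varieties},
Amer. J. Math. 86 (1964), 668--684.

\bibitem{Mori}
S.~Mori, \emph{On a generalization of complete intersections},
J. Math. Kyoto Univ. 15 (1975), 619--646.

\bibitem{Puk}
A.~V.~Pukhlikov, \emph{Birational geometry of Fano hypersurfaces of index two},
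Math. Ann. 366 (2016), 721--782.

\bibitem{Scu}
S.~Scully, \emph{Rational morphisms between quasilinear hypersurfaces}, arXiv:1111.3869.

\bibitem{Tot}
B.~Totaro, \emph{Birational geometry of quadrics in characteristic \(2\)},
J. Algebraic Geom. 17 (2008), 577--597.

\bibitem{Voi}
C.~Voisin, \emph{Hodge theory and complex algebraic geometry II},
Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
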